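\documentclass[11pt, a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\ba}{\mathbf{A}}
\newcommand{\bn}{\mathbf{N}}
\newcommand{\bz}{\mathbf{Z}}
\newcommand{\bq}{\mathbf{Q}}
\newcommand{\br}{\mathbf{R}}
\newcommand{\bp}{\mathbf{P}}
\newcommand{\gm}{\mathbb{G}_{m}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\ck}{\mathcal{K}}
\newcommand{\ct}{\mathcal{T}}
\newcommand{\ka}{\mathfrak{a}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\val}{\mathrm{val}}
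\newcommand{\vol}{\mathrm{vol}}
\newcommand{\pic}{\mathrm{Pic}}
\newcommand{\av}{\overline{\Theta}}
\newcommand{\ep}{\epsilon}

\title{Manin's conjecture for torus quotients of flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Manin and Peyre, over any number field, for the smooth projective torus quotients of the cone over a split flag variety of any Lie type, when the action is free and there is no unstable divisor. When the torus acts with finite stabilizers, we obtain an asymptotic formula of the same shape for the height of a minimal model, and for the heights of Darda and Yasuda with a large raising function.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a number field, $G$ a split simply connected semisimple group over $F$, and $T$ a split maximal torus. Let $P\supset T$ be a parabolic subgroup containing no simple factor of $G$. We call \emph{cone over $G/P$} the spectrum $Z_{0}$ of its Cox ring, and for $m\geq 0$ we put $Z=Z_{0}\times \mathbb{A}^{m}$. This is a closed subvariety of a representation
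$$
V=\bigoplus_{i\in I}V_{i}
$$
of $G$, each $V_{i}$ being a fundamental representation or a trivial line. Let $D\subset \mathrm{GL}(V)$ be the torus generated by $T$ and by the group $\gm^{I}$ of homotheties of the $V_{i}$.

Take a subtorus $S\subset D$ of dimension $b\geq 1$, and an element $\xi\in X^{*}(S)\otimes\br$ which vanishes on no non-zero cocharacter of $S$. A point $x\in V$ is \emph{$\xi$-stable} if $\xi$ lies in the convex cone spanned by the weights of $S$ which occur in $x$. The $\xi$-stable points of $Z$ form an open subset $Z^{\xi}$. It is both the stable and the semi-stable locus for any rational character near $\xi$, so there is a geometric quotient
$$
X=Z^{\xi}/S.
$$
We assume throughout:
\begin{enumerate}
\item[(A1)] the weights of $S$ in $V$ lie in an open half-space, so that $X$ is projective;
\item[(A2)] the complement of $Z^{\xi}$ in $Z$ has codimension at least $2$.
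\end{enumerate}
If $m=0$ and $S\supset\gm^{I}$, then $X$ is a GIT quotient of $G/P$ by the torus $S/\gm^{I}$. For $S=D$ it is called a weight variety.

When $Z^{\xi}$ is smooth and $S$ acts freely on it, $X$ is a smooth projective variety of Picard number $b$ with Cox ring $F[Z]$. Manin's conjecture \cite{fmt}, \cite{bm}, with the constant of Peyre \cite{p1}, then predicts the number of its rational points of bounded anticanonical height. We prove this prediction.

\begin{thm}\label{main1}
Suppose that $Z^{\xi}$ is smooth and that $S$ acts freely on it. Let $H$ be the height attached to any adelic metric on the anticanonical bundle of $X$. For every sufficiently small dense open subset $X'\subset X$,
$$
\#\{x\in X'(F)\mid H(x)\leq B\}\sim \alpha(X)\tau(X)\,B(\log B)^{b-1}\qquad (B\to\infty),
$$
where $\alpha(X)\tau(X)$ is Peyre's constant. These points are equidistributed in the adelic space of $X$ with respect to the Tamagawa measure.
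\end{thm}

Outside type $A$, the stabilizers in $S$ are often non-trivial, and it is natural to count the points of the stack $[Z^{\xi}/S]$, i.e. the orbits of $S(F)$ in $Z^{\xi}(F)$. At each finite place, such an orbit has an essentially unique integral model which is minimal with respect to $\xi$. The size of this model defines the \emph{minimal height} (see \S\ref{secmin}), in the same way as the naive height of an elliptic curve is defined by a minimal equation.

\begin{thm}\label{main2}
Assume only (A1) and (A2), and let $H$ be the minimal height. There is a constant $C>0$ such that, for every sufficiently small $S$-invariant dense open subset $Z'\subset Z^{\xi}$,
$$
\#\{x\in Z'(F)/S(F)\mid H(x)\leq B\}\sim C\,B(\log B)^{b-1}.
$$
If $Z^{\xi}$ is smooth, the same holds for the anticanonical height of Darda and Yasuda attached to any raising function which is large enough on the twisted sectors.
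\end{thm}

The constant $C$ is given in Theorem \ref{general}. When the stack is Fano, the last assertion is the conjecture of \cite{dy} for these raising functions. Small raising functions are not covered, see Remark \ref{limits}.

Several cases of Theorem \ref{main1} are classical. For $S=\gm^{I}$ and $m=0$ we have $X=G/P$, treated by Franke, Manin and Tschinkel \cite{fmt} and by Peyre \cite{p1}. For $G=1$ we get the split toric varieties, treated by Batyrev and Tschinkel \cite{bt} and by Salberger \cite{sa}. Strauch and Tschinkel \cite{st} treated the toric bundles over $G/P$. In all these cases $S$ commutes with $G$ and $X$ has a dense orbit. A dense orbit is also the setting of \cite{clt}, \cite{go} and of the recent preprint \cite{eq}, but in general our varieties have none. The first example without one is the split del Pezzo surface of degree $5$, a weight variety of $\mathrm{Gr}(2,5)$. It was treated over $\bq$ by de la Bret\`eche \cite{br}, and over number fields by Bernert and Derenthal \cite{bd}, with error terms which we do not obtain. Over function fields, Bourqui \cite{bou} studied a family of varieties whose Cox ring is that of a quadric. The conjecture for stacks is known for toric stacks \cite{dy2} and for some modular curves \cite{dh}. Further examples covered by Theorem \ref{main1} are given in Remark \ref{examples}.

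As in the universal torsor method \cite{sa}, \cite{p2}, we lift the problem to $Z$. We must then count the integral points of $Z$ in boxes stretched by $S$, and a positive proportion of the answer comes from extremely skew boxes. A skew box is long in the directions of some unipotent subgroup. Averaging over this subgroup, as for the constant term of an Eisenstein series, gives a sharp upper bound for all boxes. Together with a mixing argument in the centralizer of $S$, it also gives an asymptotic formula (Theorem \ref{equi}). For boxes stretched only by $\gm^{I}$, results of this kind are in \cite{ms} and \cite{hs}. The points with an unstable reduction are then removed by a version of Ekedahl's sieve \cite{e}, \cite{bh}, carried out along the root subgroups.

\subsection*{Notations}

Let $\ba=F_{\infty}\times\ba_{\mathrm{fin}}$ be the adele ring of $F$, with the normalized absolute values $|\cdot|_{v}$ and the idelic norm $|\cdot|$. For $v$ finite, $\co_{v}$, $\pi_{v}$ and $q_{v}$ denote the ring of integers, a uniformizer and the order of the residue field. The Haar measures on the $F_{v}$ are chosen so that the $\co_{v}$ and $\ba/F$ have volume $1$. We use three standard facts.
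\begin{enumerate}
\item[(F1)] Let $r_{v}>0$ be almost all equal to $1$. The number of $t\in F^{\times}$ with $|t|_{v}\leq r_{v}$ for all $v$ is $O(\prod r_{v})$, and it is zero if $\prod r_{v}<1$.
\item[(F2)] For $g\in C_{c}(\ba^{I})$ and $a\in(\ba^{\times})^{I}$, the sum $\prod_{i}|a_{i}|^{-1}\sum_{c\in F^{I}}g(c/a)$ tends to $\int g$ as $\min_{i}|a_{i}|\to\infty$.
\item[(F3)] There is a closed ball $\Omega_{\infty}\subset F_{\infty}$ centered at $0$ such that $\Omega_{0}=\Omega_{\infty}\times\prod\co_{v}$ satisfies $a\Omega_{0}+F=\ba$ for every idele $a$ with $|a|\geq 1$.
\end{enumerate}
Groups act on functions by $(gf)(x)=f(g^{-1}x)$. We regard the roots of $G$ as characters of $D$, and write $u_{\alpha}:\mathbb{G}_{a}\to U_{\alpha}$ for the root subgroups. The set of roots of a subgroup $U$ is $\Phi(U)$. Elements of the Weyl group $W$ are represented in $G(\bz)$. Let $\Psi$ be the set of weights of $D$ in $V$, and put
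$$
\ka=X_{*}(S)\otimes\br,\qquad \cc=\{\lambda\in\ka\mid\langle\psi,\lambda\rangle\geq 0,\ \forall\,\psi\in\Psi\}.
$$
By (A1), the cone $\cc$ has non-empty interior. For $h\in S(\ba)$, we define $\log|h|\in\ka$ by $\langle\psi,\log|h|\rangle=\log|\psi(h)|$ for all characters $\psi$.

\section{Recall on the cone over a flag variety}

\subsection{The open cell}

We refer to \cite{adhl} for Cox rings. The ring $F[Z]$ is factorial and its units are constant.

Choose the positive roots so that $P$ contains the negative Borel subgroup, and let $N$ be the unipotent radical of the positive one. Let $L\supset T$ be the Levi factor of $P$, and $U\subset N$ the unipotent radical of the opposite parabolic subgroup. Write $I=I_{0}\sqcup I_{1}$, where $I_{0}$ indexes the simple roots $\alpha_{i}$ outside $L$ and $I_{1}$ indexes the trivial lines. For $i\in I_{0}$, let $\varpi_{i}$ be the fundamental weight, and define $m_{i}\geq 2$ by
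$$
\sum_{\alpha\in\Phi(U)}\alpha=\sum_{i\in I_{0}}m_{i}\varpi_{i}\quad\text{on }T.
$$
For $i\in I_{1}$, put $\varpi_{i}=0$ and $m_{i}=1$. The representation $V_{i}$ has a lowest weight vector $e_{i}$ of weight $-\varpi_{i}$ under $T$; let $\gamma_{i}$ be its weight under $D$. The variety $Z$ is the union of the $G$-translates of the span of the $e_{i}$.

The coefficient $c_{i}(x)$ of $e_{i}$ in $x$ is an $N$-invariant linear form. Let $Z^{\circ}\subset Z$ be the open set on which no $c_{i}$ vanishes. If we identify $c\in\gm^{I}$ with $\sum c_{i}e_{i}$, then $(u,c)\mapsto uc$ is an isomorphism $U\times\gm^{I}\to Z^{\circ}$.

The points of $Z$ whose components $x_{i}$, $i\in I_{0}$, are all non-zero form the smooth open subset $G/[P,P]\times\mathbb{A}^{m}$. It carries a nowhere vanishing $G$-invariant volume form, which on $Z^{\circ}$ reads
$$
\omega=du\wedge\bigwedge_{i\in I}c_{i}^{m_{i}-1}dc_{i}.
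$$
The torus $D$ multiplies $\omega$ by the character
\begin{equation}\label{chi}
\chi=\sum_{\alpha\in\Phi(U)}\alpha+\sum_{i\in I}m_{i}\gamma_{i}.
\end{equation}
This character is trivial on $T$ and $W$-invariant. It is the sum over $i$ of $m_{i}$ times the barycenter of the weights of $V_{i}$, hence it is positive on $\cc\setminus\{0\}$.

Let $Z^{*}\subset Z^{\circ}$ be the dense open set of points with a non-zero component in every weight space of $D$. It is stable under $D$ and $W$, it is contained in $Z^{\xi}$, and $S$ acts freely on it.

\subsection{Local integrals}

Fix in each $V_{i}$ an admissible $\bz$-lattice in which $e_{i}$ is primitive. This defines $Z(\co_{v})$, and a $G(\co_{v})$-invariant norm $\|\cdot\|_{v}$ on $V_{i}(F_{v})$ for $v$ finite. For $v$ infinite we take a norm invariant under the standard maximal compact subgroup, normalized by $\|te_{i}\|_{v}=|t|_{v}$.

Let $W_{L}$ be the Weyl group of $L$, $w_{L}$ its longest element, and $\rho$ the half sum of the positive roots. For $w\in W$ of maximal length in $wW_{L}$, put $U_{w}=N\cap w^{-1}Nw$. This is a subgroup of $U$, and $U_{w_{L}}=U$.

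\begin{thm}[Gindikin-Karpelevich, Langlands \cite{l}]\label{gk}
Let $\sigma_{i}\in\br$ and $\sigma=\sum\sigma_{i}\varpi_{i}$. If $\langle\sigma-\rho,\alpha^{\vee}\rangle>0$ for all $\alpha\in\Phi(U_{w})$, the integral
$$
J_{v}(w,\sigma)=\int_{U_{w}(F_{v})}\prod_{i}\|ue_{i}\|_{v}^{-\sigma_{i}}\,du
$$
converges at every place $v$, and for $v$ finite
$$
J_{v}(w,\sigma)=\prod_{\alpha\in\Phi(U_{w})}\frac{1-q_{v}^{-1-\langle\sigma-\rho,\alpha^{\vee}\rangle}}{1-q_{v}^{-\langle\sigma-\rho,\alpha^{\vee}\rangle}}.
$$
\end{thm}

We have $\sum m_{i}\varpi_{i}-\rho=w_{L}\rho$, and $w_{L}$ permutes $\Phi(U)$. So if $\sigma_{i}=m_{i}+s_{i}$ and $\alpha\in\Phi(U)$, then
\begin{equation}\label{exponent}
\langle\sigma-\rho,\alpha^{\vee}\rangle=
\begin{cases}
1+s_{i}&\text{if }\alpha=w_{L}\alpha_{i},\ i\in I_{0},\\
n_{\alpha}+\sum_{i}s_{i}\langle\varpi_{i},\alpha^{\vee}\rangle,\ \text{with }n_{\alpha}\geq 2,&\text{otherwise.}
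\end{cases}
\end{equation}

We extend the measure $|\omega|_{v}$ by zero from $Z^{\circ}(F_{v})$ to $Z(F_{v})$. Integrating first over $c$ and applying Theorem \ref{gk} with $s=0$, we see that it is finite on compact sets. For a function $f$ on $Z(F_{v})$, put
$$
f^{U}(c)=\prod_{i}|c_{i}|_{v}^{m_{i}-1}\int_{U(F_{v})}f(uc)\,du,\qquad c\in(F_{v}^{\times})^{I},
$$
so that $\int f^{U}(c)\,dc=\int f\,|\omega|_{v}$.

\begin{lem}\label{local}
For $v$ finite and $f=\one_{Z(\co_{v})}$, we have
$$
f^{U}=\sum_{k\in\bn^{I}}\ep_{v}(k)\,\one_{\prod_{i}\pi_{v}^{k_{i}}\co_{v}},\qquad \sum_{k}|\ep_{v}(k)|\,q_{v}^{-\sum k_{i}}\leq 1+O(q_{v}^{-2}).
$$
Moreover $\vol\,Z(\co_{v})=1+O(q_{v}^{-2})$.
\end{lem}

\begin{proof}
The function $f^{U}$ is supported in $\co_{v}^{I}$ and depends only on the valuations of the $c_{i}$, so it has a unique expansion of this form. Compute the integral of $\prod|c_{i}|_{v}^{s_{i}}$ over $Z(\co_{v})$ in two ways: by the expansion, and by integrating first over $|c_{i}|_{v}\leq\|ue_{i}\|_{v}^{-1}$. With $\sigma_{i}=m_{i}+s_{i}$, we get an identity of power series in the $q_{v}^{-s_{i}}$,
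$$
\sum_{k}\ep_{v}(k)\prod_{i}q_{v}^{-k_{i}(1+s_{i})}=J_{v}(w_{L},\sigma)\prod_{i\in I_{0}}\frac{1-q_{v}^{-1-s_{i}}}{1-q_{v}^{-m_{i}-s_{i}}}.
$$
By (\ref{exponent}), the factors $1-q_{v}^{-1-s_{i}}$ cancel. What remains is a fixed number of factors $(1-q_{v}^{-n}y)^{\pm1}$, where $n\geq 2$ and $y$ is a monomial in the $q_{v}^{-s_{i}}$. Both estimates follow on taking $s=0$.
\end{proof}

In particular $dx=\prod_{v}|\omega|_{v}$ is a Radon measure on $Z(\ba)$, invariant under $G(\ba)$.

\begin{lem}\label{codim}
Let $\ce$ be a closed subscheme of the integral model of $Z$, whose generic fiber has codimension at least $2$. The points of $Z(\co_{v})$ with reduction in $\ce$ form a set of volume $O(q_{v}^{-2})$.
\end{lem}

\begin{proof}
For $i\in I_{0}$, the points with $x_{i}$ divisible by $\pi_{v}$ have volume $q_{v}^{-m_{i}}\vol\,Z(\co_{v})$, and $m_{i}\geq2$. For almost all $v$, the other points lie on a smooth model on which $\omega$ is a generator. There each residue class has volume $q_{v}^{-\dim Z}$, while $\ce$ has $O(q_{v}^{\dim Z-2})$ points modulo $v$.
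\end{proof}

\section{Minimal models and heights}\label{secmin}

\subsection{The $\xi$-minimal models}

We use the genericity of $\xi$ to break the ties in a convex problem. A generic parameter plays a similar role for Higgs bundles in Chaudouard and Laumon \cite{cl}, and for the affine grassmannian in Chen \cite{ch}.

Let $v$ be a finite place. For $x\in Z^{\xi}(F_{v})$, write $x=\sum x_{\psi}$ according to the weights of $S$, and let $\val(x_{\psi})$ be the least valuation of a coordinate of $x_{\psi}$. Consider the polyhedron
$$
\Pi_{v}(x)=\{\lambda\in\ka\mid\langle\psi,\lambda\rangle\leq\val(x_{\psi}),\ \forall\,\psi\}.
$$
A cocharacter $\lambda$ lies in it if and only if $\lambda(\pi_{v})^{-1}x$ is integral.

Since $\xi$ is in the interior of the cone spanned by the weights of $x$, the part of $\Pi_{v}(x)$ on which $\xi$ is at least a given number is compact. Since $\Pi_{v}(x)-\cc\subset\Pi_{v}(x)$, every point of $\Pi_{v}(x)$ is at a bounded distance from $\Pi_{v}(x)\cap X_{*}(S)$, uniformly in $v$ and $x$. Hence $\xi$ attains its maximum on $\Pi_{v}(x)\cap X_{*}(S)$ at a point $\lambda_{v}(x)$, and its maximum on $\Pi_{v}(x)$ at a rational point $\lambda_{v}^{*}(x)$. Both are unique because $\xi$ is generic. By linear programming duality, $\lambda_{v}^{*}(x)$ is characterized in $\Pi_{v}(x)$ by the property that $\xi$ lies in the cone spanned by the $\psi$ for which equality holds.

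\begin{defn}
We say that $x$ is \emph{$\xi$-minimal} if $\lambda_{v}(x)=0$. The set of these points is denoted $Z_{v}^{\min}$.
\end{defn}

Thus $Z^{\xi}(F_{v})$ is the disjoint union of the sets $\lambda(\pi_{v})Z_{v}^{\min}$, $\lambda\in X_{*}(S)$. An integral point has $\xi$-stable reduction if and only if $\lambda_{v}^{*}(x)=0$, and it is then $\xi$-minimal.

Let $|dh/h|_{v}$ be the measure on $S(F_{v})$ given by the standard invariant form. We put $dh_{v}=|dh/h|_{v}$ for $v$ infinite, and $dh_{v}=(1-q_{v}^{-1})^{-b}|dh/h|_{v}$ for $v$ finite, so that $S(\co_{v})$ has volume $1$.

\begin{prop}\label{minimal}
\begin{enumerate}
\item The set $Z_{v}^{\min}$ is compact and open in $Z^{\xi}(F_{v})$.
\item The points $\lambda_{v}^{*}(x)$, $x\in Z_{v}^{\min}$, are bounded independently of $v$ and $x$.
\item For every place $v$, there is a non-negative $f_{v}\in C_{c}(Z^{\xi}(F_{v}))$ such that
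\begin{equation}\label{partition}
\int_{S(F_{v})}f_{v}(h^{-1}x)\,dh_{v}=1,\qquad\forall\,x\in Z^{\xi}(F_{v}).
\end{equation}
For $v$ finite we can take $f_{v}=\one_{Z_{v}^{\min}}$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The points $x\in Z(\co_{v})$ such that $\lambda(\pi_{v})^{-1}x$ is integral for some cocharacter $\lambda$ with $\langle\xi,\lambda\rangle>0$ form an open set. By separation, it contains all the points which are not $\xi$-stable. Its complement is therefore $Z_{v}^{\min}$, which is compact.

Let $x\in Z_{v}^{\min}$. The condition $\langle\xi,\lambda\rangle\geq0$ and the inequalities attached to the non-zero $x_{\psi}$ define a compact set. For $x'$ near $x$, the latter inequalities are unchanged, and the others hold on this compact set. So $x'\in Z_{v}^{\min}$.

(2) The point $\lambda^{*}=\lambda_{v}^{*}(x)$ is at a bounded distance from a lattice point of $\Pi_{v}(x)$, so $\langle\xi,\lambda^{*}\rangle\leq C$ for a constant $C$. We also have $\langle\psi,\lambda^{*}\rangle=\val(x_{\psi})\geq0$ for a set of weights $\psi$ whose cone contains $\xi$ in its interior. These inequalities confine $\lambda^{*}$ to one of finitely many compact sets.

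(3) Only the infinite places remain. Define $\Pi_{v}(x)$ with $-\log\|x_{\psi}\|$ in place of $\val(x_{\psi})$, for some norms on the weight spaces. The existence of $\lambda_{v}^{*}(x)$ shows that every orbit of $S(F_{v})$ meets the set of points $x$ such that all $\|x_{\psi}\|\leq1$ and $\xi$ lies in the cone spanned by the $\psi$ with $\|x_{\psi}\|=1$. This is a compact subset of $Z^{\xi}(F_{v})$. The action on the stable locus is proper. So we can take a non-negative function in $C_{c}(Z^{\xi}(F_{v}))$ which is positive on this set, and divide it by its integral along the orbits.
\end{proof}

\subsection{Admissible heights}

\begin{defn}
An \emph{admissible height} is a family of continuous functions $H_{v}:Z^{\xi}(F_{v})\to\br_{>0}$ such that
\begin{enumerate}
\item $H_{v}(hx)=|\chi(h)|_{v}H_{v}(x)$ for $h\in S(F_{v})$;
\item for almost all $v$, we have $H_{v}\geq1$ on $Z_{v}^{\min}$, with equality at the points with $\xi$-stable reduction.
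\end{enumerate}
\end{defn}

The product $H=\prod_{v}H_{v}$ is then a function on $Z^{\xi}(F)/S(F)$. The \emph{minimal height} is obtained by taking $H_{v}=1$ on $Z_{v}^{\min}$ for every finite $v$, with any choice at the infinite places.

\begin{prop}\label{heights}
The heights in Theorems \ref{main1} and \ref{main2} are admissible.
\end{prop}

\begin{proof}
This is clear for the minimal height. Suppose that $Z^{\xi}$ is smooth. The forms $\omega$ and $dh/h$ identify the local sections of the anticanonical bundle of $[Z^{\xi}/S]$ with the functions $s$ such that $s(hx)=\chi(h)s(x)$. A $v$-adic metric therefore has the form $|s|_{v}/H_{v}^{0}$, where $H_{v}^{0}$ satisfies (1). For almost all $v$ it comes from the integral model. The point $\lambda_{v}^{*}(x)(\pi_{v})^{-1}x$, defined over a finite extension of $F_{v}$, has $\xi$-stable reduction. Hence
$$
H_{v}^{0}(x)=q_{v}^{-\langle\chi,\lambda_{v}^{*}(x)\rangle}\qquad\text{for almost all }v.
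$$

If $S$ acts freely, the torsor $Z^{\xi}\to X$ extends for almost all $v$ to a torsor over a proper model of $X$. Its pull-back to any $\co_{v}$-point is trivial. So every orbit contains a point with $\xi$-stable reduction, and $H_{v}^{0}=1$ on $Z_{v}^{\min}$.

In general, the height of \cite{dy} attached to a raising function $\mathbf{c}$ is obtained by multiplying each $H_{v}^{0}$ by a positive continuous $S(F_{v})$-invariant function. For almost all $v$ this function is $q_{v}^{\mathbf{c}(\mathrm{res}_{v}x)}$, where $\mathrm{res}_{v}x$ is the sector through which $x$ reduces. This sector is the non-twisted one, on which $\mathbf{c}=0$, exactly when $x$ has an integral model on the stack over an unramified extension, i.e. when $\lambda_{v}^{*}(x)\in X_{*}(S)$. For $x\in Z_{v}^{\min}$ this means $\lambda_{v}^{*}(x)=0$. So (2) holds as soon as $\mathbf{c}$ exceeds, on the twisted sectors, the bound for $\langle\chi,\lambda_{v}^{*}(x)\rangle$ given by Proposition \ref{minimal}.
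\end{proof}

\section{Equidistribution in skew boxes}

A \emph{box} is a set $\ck=\{x\in Z(\ba)\mid\|x_{i}\|_{v}\leq R_{v},\ \forall\,i,v\}$, with $R_{v}=1$ for almost all $v$. Every compact set lies in the interior of a box. For a subvariety $Y\subset Z$, a function $f$ on $Z(\ba)$ and $h\in D(\ba)$, put
\begin{align*}
\Theta(Y,f,h)&=|\chi(h)|^{-1}\sum_{x\in Y(F)}f(h^{-1}x),\\
\av(f,h)&=|\chi(h)|^{-1}\sum_{c\in(F^{\times})^{I}}\int_{U(\ba)}f(h^{-1}uc)\,du.
\end{align*}

\subsection{A uniform upper bound}

Let $U'\subset N$ be a subgroup normalized by $T$, and let $a_{\alpha}$, $\alpha\in\Phi(U')$, be ideles of norm at least $1$. By (F3) and induction along a central series, we have
\begin{equation}\label{cover}
\Big(\prod_{\alpha\in\Phi(U')}u_{\alpha}(a_{\alpha}\Omega_{0})\Big)\,U'(F)=U'(\ba),
\end{equation}
the product being ordered by increasing height.

Put $\Omega=\prod_{\alpha\in\Phi(U)}u_{\alpha}(\Omega_{0})$. We say that $h\in D(\ba)$ is \emph{positive} if $|\alpha(h)|\geq1$ for all $\alpha\in\Phi(U)$. In this case $h\Omega h^{-1}$ contains a fundamental domain $\cf$ for $U(\ba)/U(F)$, of volume $1$, and
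\begin{equation}\label{unfold}
\av(f,h)=\int_{\cf}\Theta\big(Z^{\circ},(h^{-1}yh)^{-1}f,h\big)\,dy.
\end{equation}
Consequently, for $h$ positive and $\ck\subset Z(\ba)$ compact,
\begin{equation}\label{thicken}
\Theta(Z^{\circ},\one_{\ck},h)\leq\av(\one_{\Omega\ck},h).
\end{equation}

\begin{lem}\label{average}
Let $\Sigma$ be a finite set of places containing the infinite ones. Let $f=\otimes f_{v}$, with $f_{v}=\one_{Z(\co_{v})}$ for $v\notin\Sigma$.
\begin{enumerate}
\item Suppose that $f_{v}=\one_{\ck_{v}}$ for $v\in\Sigma$, with $\ck_{v}$ compact. Let $\ck_{v}^{\sharp}$ be the union of the $z\ck_{v}$, for $z\in(F_{v}^{\times})^{I}$ with $1/2<|z_{i}|_{v}<2$. Then for all $h\in D(\ba)$,
$$
\av(f,h)\leq C^{|\Sigma|}\prod_{v\in\Sigma}\vol(\ck_{v}^{\sharp}),
$$
where $C$ depends only on $Z$ and $F$.
\item If $f_{v}\in C_{c}(Z^{\circ}(F_{v}))$ for $v\in\Sigma$, then $\av(f,h)\to\int f\,dx$ as $\min_{i}|\gamma_{i}(h)|\to\infty$.
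\end{enumerate}
\end{lem}

\begin{proof}
Put $a_{i}=\gamma_{i}(h)$ and $f^{U}=\otimes f_{v}^{U}$. The substitution $u\mapsto huh^{-1}$, the equality (\ref{chi}) and the product formula give
$$
\av(f,h)=\prod_{i}|a_{i}|^{-1}\sum_{c\in(F^{\times})^{I}}f^{U}(c/a).
$$
If we replace $f^{U}$ by the characteristic function of an adelic polydisc centered at $0$, then by (F1) the right side is at most a constant times the volume of the polydisc.

(1) For $v\in\Sigma$, cut $(F_{v}^{\times})^{I}$ into shells: fix the $|c_{i}|_{v}$ if $v$ is finite, and impose $2^{k_{i}-1}<|c_{i}|_{v}\leq2^{k_{i}}$ if $v$ is infinite. On each shell, the supremum of $f_{v}^{U}$ is at most a constant times the infimum of $(\one_{\ck_{v}^{\sharp}})^{U}$. Each shell fills a proportion at least $2^{-|I|}$ of the smallest polydisc centered at $0$ which contains it. So $f_{v}^{U}$ is bounded by a positive combination of characteristic functions of polydiscs, of total integral $O(\vol\,\ck_{v}^{\sharp})$. For $v\notin\Sigma$, Lemma \ref{local} gives such a bound with total integral $1+O(q_{v}^{-2})$. It remains to multiply these bounds.

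(2) Expand $f_{v}^{U}$, $v\notin\Sigma$, by Lemma \ref{local}. Each term of the resulting expansion of $f^{U}$ lies in $C_{c}(\ba^{I})$ and vanishes when some $c_{i}=0$, so (F2) applies to it. The bound for polydiscs and Lemma \ref{local} give a summable majorant independent of $a$. We conclude by dominated convergence.
\end{proof}

\begin{cor}\label{upper}
For every box $\ck$, the quantity $\Theta(Z^{\circ},\one_{\ck},h)$ is bounded for $h$ positive, and $\Theta(Z^{*},\one_{\ck},h)$ is bounded on the whole of $D(\ba)$.
\end{cor}

\begin{proof}
The first assertion follows from (\ref{thicken}) and Lemma \ref{average}. For the second, every $h$ has a positive conjugate under $W$, and $W$ preserves $Z^{*}$, $\ck$ and $\chi$.
\end{proof}

\subsection{The lower cells}

\begin{defn}
An element $\lambda\in\ka$ is \emph{regular} if it lies in the interior of $\cc$, and $\langle\alpha,\lambda\rangle\neq0$ for every root $\alpha$ which is non-trivial on $S$. A sequence $h_{n}\in S(\ba)$ is \emph{regular} if $\ell_{n}^{-1}\log|h_{n}|$ tends to a regular element $\lambda_{\infty}$, for some $\ell_{n}\to+\infty$.
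\end{defn}

Until the end of \S\ref{secsieve} we fix a regular sequence. After conjugating $S$, $\xi$ and the sequence by an element of $W$, we may assume that $\lambda_{\infty}$ is dominant. The centralizer $M$ of $S$ in $G$ is then the Levi factor of a parabolic subgroup $Q=MU_{Q}$ containing $N$. There is $\ep>0$ such that, for $n$ large,
\begin{equation}\label{long}
|\beta(h_{n})|\geq e^{\ep\ell_{n}},\qquad\forall\,\beta\in\Phi(U_{Q}).
\end{equation}
In particular $|\alpha(h_{n})|\geq1$ for every positive root $\alpha$. Put $Z^{Q}=Q\cdot Z^{\circ}$. Unlike $Z^{\circ}$, this open set is always invariant under $M$.

\begin{lem}\label{lower}
For every box $\ck$, we have $\Theta(Z^{Q}\setminus Z^{\circ},\one_{\ck},h_{n})\to0$.
\end{lem}

\begin{proof}
By the Bruhat decomposition, $Z^{Q}\setminus Z^{\circ}$ is the union of the cells
$$
Z_{w}=N_{w}\,w\,\gm^{I}\cong N_{w}\times\gm^{I},\qquad N_{w}=wU_{w}w^{-1}\subset N,
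$$
where $w\in W_{M}W_{L}\setminus W_{L}$ has maximal length in $wW_{L}$. Fix such a $w$. The shortest element $ww_{L}$ of the coset is non-trivial, so $ww_{L}\alpha_{i}<0$ for some $i\in I_{0}$. This means that $w_{L}\alpha_{i}\notin\Phi(U_{w})$.

Put $\sigma_{i}=m_{i}-\delta$, and $\sigma_{j}=m_{j}+\delta'$ for $j\neq i$. Here $\delta>0$ is small and fixed, and $\delta'>0$ will be chosen below. All the $\sigma_{j}$ are at least $1$. By (\ref{exponent}), we have $\langle\sigma-\rho,\alpha^{\vee}\rangle>1$ for $\alpha\in\Phi(U_{w})$. So $\prod_{v}J_{v}(w,\sigma)$ converges.

Write $h=h_{n}$. Applying (\ref{cover}) to $N_{w}$, we find a box $\ck'$ independent of $n$ such that
$$
|\chi(h)|\,\Theta(Z_{w},\one_{\ck},h)\leq\int_{N_{w}(\ba)}\#\{c\in(F^{\times})^{I}\mid h^{-1}ywc\in\ck'\}\,dy.
$$
By both parts of (F1), the integrand is $O(\prod_{j}\prod_{v}\|h^{-1}ywe_{j}\|_{v}^{-\sigma_{j}})$. After the substitution $y\mapsto hyh^{-1}$, the integral is therefore at most a constant times
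$$
\prod_{\alpha\in\Phi(N_{w})}|\alpha(h)|\cdot\prod_{j}|(w\gamma_{j})(h)|^{\sigma_{j}}.
$$
Since $w\in W_{M}W_{L}$, the characters $w\gamma_{j}$ and $\gamma_{j}$ agree on $S$. For the same reason, the roots in $w\Phi(U)\setminus\Phi(N_{w})$ are roots of $M$, hence trivial on $S$. Applying $w$ to (\ref{chi}), we obtain
$$
\Theta(Z_{w},\one_{\ck},h_{n})\ll|\gamma_{i}(h_{n})|^{-\delta}\prod_{j\neq i}|\gamma_{j}(h_{n})|^{\delta'}.
$$
As $\langle\gamma_{i},\lambda_{\infty}\rangle>0$, this tends to $0$ for $\delta'$ small enough.
\end{proof}

\subsection{The limit measure}

In the directions of $M$ the boxes are not stretched. There we use the following well-known consequence of the mixing theorem of Howe and Moore \cite{hm}. The argument goes back to Margulis, see \cite[\S2]{km}.

\begin{thm}\label{mixing}
Let $\Gamma$ be a lattice in a connected semisimple Lie group $\mathsf{G}$ with finite center. Let $(b_{s})$ be an $\br$-diagonalizable one-parameter subgroup with non-trivial projection to every simple factor, and let $\mathsf{U}=\{y\mid b_{s}yb_{s}^{-1}\to1\text{ as }s\to+\infty\}$. For $\varphi\in C_{c}(\mathsf{U})$ and $\phi$ bounded and continuous on $\Gamma\backslash\mathsf{G}$,
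$$
\lim_{s\to+\infty}\int_{\mathsf{U}}\varphi(y)\phi(yb_{s})\,dy=\int_{\mathsf{U}}\varphi\cdot\int_{\Gamma\backslash\mathsf{G}}\phi,
$$
where $\Gamma\backslash\mathsf{G}$ has its invariant probability measure.
\end{thm}

By tightness and the Arzel\`a-Ascoli theorem, the convergence is uniform when $\phi$ varies in a uniformly bounded equicontinuous family.

\begin{thm}\label{equi}
Let $(h_{n})$ be a regular sequence, and $Z'\subset Z^{*}$ an $S$-invariant dense open subset. For all $f\in C_{c}(Z(\ba))$,
$$
\lim_{n\to\infty}\Theta(Z',f,h_{n})=\int_{Z(\ba)}f\,dx.
$$
\end{thm}

\begin{proof}
By Corollary \ref{upper} and Lemma \ref{lower}, the measures $\mu_{n}=\Theta(Z^{Q},\cdot,h_{n})$ are bounded on every box. Passing to a subsequence, we may assume that they converge vaguely to a measure $\mu$, which is also the limit of the $\Theta(Z^{\circ},\cdot,h_{n})$. It suffices to prove that $\mu=dx$. Indeed, if $Y=Z\setminus Z'$, the points of $h_{n}^{-1}Y(F)$ lie in the closed $dx$-null set $Y(\ba)$, so they will not contribute to the limit.

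\emph{Step 1. For all $i$ and $v$, the set $\{c_{i}(x_{v})=0\}$ is $\mu$-null.} Apply (\ref{thicken}) and Lemma \ref{average}(1) to the part of a box on which $|c_{i}|_{v}\leq r$. Multiplication by $\Omega$ does not change $c_{i}$, so the resulting bound tends to $0$ with $r$, uniformly in $n$.

\emph{Step 2. The measure $\mu$ is invariant under $M(F)$ and $U_{Q}(\ba)$.} Since $h_{n}$ commutes with $M$, each $\mu_{n}$ is invariant under $M(F)$. For $\beta\in\Phi(U_{Q})$, it is also invariant under $u_{\beta}(\beta(h_{n})^{-1}F)$. By (\ref{long}) and (F2), every adele is a limit of elements $t_{n}\in\beta(h_{n})^{-1}F$. So $\mu$ is invariant under $U_{\beta}(\ba)$.

\emph{Step 3. The measure $\mu$ is invariant under $U(F_{\infty})$.} Let $M'$ be the product of those simple factors of the derived group of $M$ which are not contained in $L$. It is split and simply connected, and it contains $U_{M}=U\cap M$. We have $U=(U\cap U_{Q})\rtimes U_{M}$, so we may assume that $M'\neq1$.

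The $\gamma_{i}$ and the simple roots form a basis of $X^{*}(D)\otimes\br$. Let $\theta\in X_{*}(D)\otimes\br$ take the value $-1$ on the $\alpha_{i}$, $i\in I_{0}$, and $0$ on the other elements of this basis. Put $a_{s}=\exp(s\theta)\in D(F_{\infty})$, with the same component at each infinite place. Write $a_{s}=b_{s}d_{s}$, where $(b_{s})$ is a one-parameter subgroup of $(T\cap M')(F_{\infty})$ and $d_{s}$ commutes with $M'$. Theorem \ref{mixing} applies to $(b_{s})$ in $M'(F_{\infty})$, with $\mathsf{U}=U_{M}(F_{\infty})$.

We claim that for $f'\in C_{c}(Z(\ba))$,
\begin{equation}\label{bounded}
|\chi(d_{s})|^{-1}\,|\mu(gd_{s}f')|\ll\sup|f'|,\qquad\forall\,g\in M'(\ba),\ s\in\br,
\end{equation}
with a constant depending only on a box containing the support of $f'$. By reduction theory \cite{bo}, we can write $g=g_{0}tk$, with $g_{0}\in M'(F)$, $k$ in a fixed compact subset of $M'(\ba)$, and $t\in(T\cap M')(\ba)$ such that $|\alpha(t)|\geq1$ for the positive roots of $M'$. By Step 2,
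$$
|\chi(d_{s})|^{-1}\mu(gd_{s}f')=\lim_{n}\Theta(Z^{\circ},kf',h_{n}td_{s}).
$$
For $n$ large, $h_{n}td_{s}$ is positive: for the roots of $U_{M}$ this is the choice of $t$, and for the other roots of $U$ it follows from (\ref{long}). So (\ref{bounded}) is a consequence of Corollary \ref{upper}.

Now consider the test functions
$$
f=\varphi(u)\eta(c)\otimes f_{0},\qquad f'=\varphi'(u)\eta(c)\otimes f_{0}.
$$
Here $\varphi,\varphi'\in C_{c}(U(F_{\infty}))$ with $\int\varphi'=1$, $\eta\in C_{c}((F_{\infty}^{\times})^{I})$, and $f_{0}$ is locally constant with compact support on $Z(\ba_{\mathrm{fin}})$. The element $a_{s}$ fixes the coordinates $c$, and it contracts $U(F_{\infty})$ with Jacobian $|\chi(a_{s})|=|\chi(d_{s})|$. Hence
$$
|\chi(d_{s})|^{-1}\int_{U(F_{\infty})}\varphi(y)\,(ya_{s}f')\,dy\longrightarrow f\qquad(s\to+\infty)
$$
uniformly, with supports in a fixed box. Put $\phi_{s}(g)=|\chi(d_{s})|^{-1}\mu(gd_{s}f')$ for $g\in M'(F_{\infty})$, and let $\bar\varphi$ be the integral of $\varphi$ along $(U\cap U_{Q})(F_{\infty})$. By Step 2,
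$$
\mu(f)=\lim_{s\to+\infty}\int_{U_{M}(F_{\infty})}\bar\varphi(y)\,\phi_{s}(yb_{s})\,dy.
$$
Let $K\subset M'(\ba_{\mathrm{fin}})$ be a compact open subgroup fixing $f_{0}$. By Step 2 again, the $\phi_{s}$ are left invariant under the lattice $\Gamma=M'(F)\cap K$. They are uniformly bounded by (\ref{bounded}). They are equicontinuous, by (\ref{bounded}) applied to $g_{1}f'-f'$ with $g_{1}\in M'(F_{\infty})$ near $1$. Theorem \ref{mixing} now gives
$$
\mu(f)=\lim_{s\to+\infty}\Big(\int\varphi\cdot\int_{\Gamma\backslash M'(F_{\infty})}\phi_{s}\Big).
$$
Thus $\mu(f)$ depends on $\varphi$ only through $\int\varphi$. With Step 1, this proves the invariance.

\emph{Step 4. Conclusion.} The measure $\mu$ is invariant under $U(F)U(F_{\infty})$, hence under its closure $U(\ba)$. Let $f$ be as in Lemma \ref{average}(2). Then $\Theta(Z^{\circ},y^{-1}f,h_{n})$ tends to $\mu(f)$, uniformly for $y$ in the compact set $\Omega$. By (\ref{unfold}), we get
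$$
\mu(f)=\lim_{n}\av(f,h_{n})=\int f\,dx.
$$
In view of Step 1, these functions determine $\mu$ as $\Sigma$ varies.
\end{proof}

\section{Sieving out the unstable reductions}\label{secsieve}

\begin{prop}\label{sieve}
Let $(h_{n})$ be a regular sequence and $\ck$ a box. For $R$ large, let $\ck_{R}$ be the set of $y\in\ck$ such that, for some $v$ with $q_{v}>R$, the reduction of $y_{v}$ is not $\xi$-stable. Then
$$
\limsup_{n\to\infty}\Theta(Z^{*},\one_{\ck_{R}},h_{n})=O(1/R).
$$
\end{prop}

\begin{proof}
Let $\ce_{0}$ be the unstable locus in the integral model of $Z$. It is invariant under $D$ and $M$, since these groups preserve the weight spaces of $S$. Let $\beta_{1},\dots,\beta_{l}$ be the roots of $U_{Q}$, ordered by decreasing height. We define closed subschemes $\ce_{0}\supset\ce_{1}\supset\dots\supset\ce_{l}$ by induction: the equations of $\ce_{j}$ are the coefficients in $t$ of the polynomials $g(u_{\beta_{j}}(t)x)$, where $g$ runs through a finite set of equations of $\ce_{j-1}$. The generic fiber of $\ce_{j}$ is, as a set,
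$$
E_{j}=\{x\in Z\mid U_{\beta_{1}}\cdots U_{\beta_{j}}x\subset Z\setminus Z^{\xi}\}.
$$
It is invariant under $D$, and of codimension at least $2$ by (A2). The last one, $E_{l}$, is invariant under $Q$, hence under $U$.

For $1\leq j\leq l$, the closure of $U_{\beta_{j}}E_{j-1}$ is a proper subvariety of $Z$, invariant under the split solvable group $U_{\beta_{j}}D$. So its ideal contains a non-zero function $r_{j}$ which is invariant under $U_{\beta_{j}}$ and is an eigenvector of $D$.

Take $R$ so large that the following hold for $q_{v}>R$: the component of $\ck$ at $v$ is $Z(\co_{v})$; the reduction of $\ce_{l}$ is invariant under $U$ and $D$; and $r_{j}$ is integral at $v$ and vanishes on the reduction of $\ce_{j-1}$. A point $y\in\ck_{R}$, with unstable reduction $\bar y_{v}$, falls into at least one of three cases.

\emph{(a) $\bar y_{v}\in\ce_{l}$.} This condition is invariant under $U(\co_{v})$ and $(\co_{v}^{\times})^{I}$. By (\ref{thicken}) and Lemmas \ref{average}(1) and \ref{codim}, each place $v$ contributes $O(q_{v}^{-2})$, uniformly in $n$. The total is $O(1/R)$.

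\emph{(b) $q_{v}\leq e^{\ep\ell_{n}}$.} In the definition of $\Omega$, replace $\Omega_{0}$ by $\pi_{v}\Omega_{0}$ for the roots of $U\cap U_{Q}$, where $\pi_{v}$ is viewed as an idele. By (\ref{long}) and (\ref{cover}), the inequality (\ref{thicken}) remains true for $h_{n}$. The new $\Omega$ reduces modulo $v$ into $M$, so it preserves the condition $\bar y_{v}\in\ce_{0}$. As in (a), the total is $O(1/R)$.

\emph{(c) $q_{v}>e^{\ep\ell_{n}}$ and $\bar y_{v}\in\ce_{j-1}\setminus\ce_{j}$ for some $j$.} Fix $j$, and write $\beta=\beta_{j}$. By Theorem \ref{equi}, applied to $Z^{*}$ and to $Z^{*}\cap\{r_{j}\neq0\}$, the points with $r_{j}=0$ contribute $o(1)$. Let $A$ be the set of the other points of $h_{n}^{-1}Z^{*}(F)\cap\ck$ which fall into this case for some $v$.

Put $\ct=\beta(h_{n})^{-1}F\cap\Omega_{0}$. By (F2), $|\ct|\gg|\beta(h_{n})|$. By (F1), a residue class modulo $v$ contains $O(1+|\beta(h_{n})|/q_{v})$ elements of $\ct$. For $q_{v}>e^{\ep\ell_{n}}$, this is $O(e^{-\ep\ell_{n}}|\ct|)$.

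Consider the map $(y,t)\mapsto y'=u_{\beta}(t)y$ on $A\times\ct$. Its image lies in $h_{n}^{-1}Z^{\circ}(F)\cap\ck'$ for a fixed box $\ck'$, so it has $O(|\chi(h_{n})|)$ elements by Corollary \ref{upper}. Let us bound the fiber over $y'$. Since $r_{j}$ is an eigenvector and $r_{j}(y')=r_{j}(y)\neq0$, the product formula gives
$$
\prod_{v}|r_{j}(y')|_{v}\geq e^{-O(\ell_{n})}.
$$
As $y'\in\ck'$, only $O(1)$ places with $q_{v}>e^{\ep\ell_{n}}$ satisfy $|r_{j}(y')|_{v}<1$, and the place attached to $y$ is one of them. For this place, the line $U_{\beta}\bar y'_{v}=U_{\beta}\bar y_{v}$ is not contained in $\ce_{j-1}$, because $\bar y_{v}\notin\ce_{j}$. So the reduction of $t$ is a root of a non-zero polynomial of bounded degree, which depends only on $y'$ and $v$. The fiber therefore has $O(e^{-\ep\ell_{n}}|\ct|)$ elements. It follows that $|A|\ll e^{-\ep\ell_{n}}|\chi(h_{n})|$, and case (c) contributes $o(1)$.
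\end{proof}

\section{The number of points of bounded height}

\subsection{Calculation of the asymptotic formula}

Let $f_{v}$ be as in Proposition \ref{minimal}, with $f_{v}=\one_{Z_{v}^{\min}}$ for $v$ finite. We give $\ka$ the Lebesgue measure for which $X_{*}(S)$ has covolume $1$. By Tate's thesis, the compact kernel of $\log|\cdot|:S(\ba)/S(F)\to\ka$ then has volume $\kappa=(\mathrm{Res}_{s=1}\zeta_{F}(s))^{b}$. Put
$$
\alpha_{\cc}=\frac{1}{(b-1)!}\int_{\cc}e^{-\langle\chi,\lambda\rangle}\,d\lambda.
$$
For $r>0$, the slice of $\cc$ on which $\chi=r$ has volume $\alpha_{\cc}r^{b-1}$ for the measure $d\lambda/d\chi$.

\begin{thm}\label{general}
Let $H$ be an admissible height, and $Z'\subset Z^{*}$ an $S$-invariant dense open subset. The number $\mathcal{N}(B)$ of points $x\in Z'(F)/S(F)$ with $H(x)\leq B$ satisfies
$$
\mathcal{N}(B)\sim\alpha_{\cc}\,\kappa\prod_{v}\Big(\int_{Z^{\xi}(F_{v})}f_{v}H_{v}^{-1}\,|\omega|_{v}\Big)\cdot B(\log B)^{b-1}.
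$$
The product converges to a positive number.
\end{thm}

\begin{proof}
Each factor is positive by (\ref{partition}), and it is $1+O(q_{v}^{-2})$ by Lemmas \ref{local} and \ref{codim}. Put $f=\otimes f_{v}$, and let $\nu$ be the finite measure $f\,dx$. On the support of $f$, the product $H=\prod H_{v}$ takes its values in $[e^{t_{0}},+\infty]$ for some $t_{0}\in\br$. For $h\in S(\ba)$ and $t\in\br$, put
$$
n(h,t)=\Theta(Z',f\cdot\one_{H\leq e^{t}},h).
$$
The group $S(F)$ acts freely on $Z'(F)$, and $H(x)=|\chi(h)|H(h^{-1}x)$. So (\ref{partition}) gives
\begin{equation}\label{integral}
\mathcal{N}(B)=\int_{S(\ba)/S(F)}|\chi(h)|\;n\big(h,\log B-\log|\chi(h)|\big)\,dh.
\end{equation}

The function $n(h,t)$ is bounded, by Corollary \ref{upper}, and it vanishes for $t<t_{0}$. If it is non-zero, there is $x\in Z^{*}(F)$ with $h^{-1}x$ in the support of $f$. The product formula, applied to a non-zero coordinate of $x$ of each weight, shows that $|\psi(h)|\gg1$ for all $\psi\in\Psi$. So $\log|h|\in\cc-\lambda_{0}$ for a fixed $\lambda_{0}\in\cc$.

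We claim that for every regular sequence, and every $t$ such that $\nu(H=e^{t})=0$,
\begin{equation}\label{limit}
n(h_{n},t)\longrightarrow\nu(H\leq e^{t}).
\end{equation}
Let $f^{R}$ be obtained from $f$ by replacing $f_{v}$ by $\one_{Z(\co_{v})}$ for $q_{v}>R$, and let $H^{R}$ be the product of the $H_{v}$ over the remaining places. For $\phi$ continuous on $[0,+\infty]$, the function $f^{R}\phi(H^{R})$ lies in $C_{c}(Z(\ba))$, so Theorem \ref{equi} applies to it. For $R$ large it agrees with $f\phi(H)$ outside $\ck_{R}$, where $\ck$ is a fixed box. The set $\ck_{R}$ contributes $O(1/R)$ to the limit of the sums by Proposition \ref{sieve}, and to the integral by Lemma \ref{codim}. Letting $R\to\infty$, we get $\Theta(Z',f\phi(H),h_{n})\to\int\phi(H)\,d\nu$. This implies (\ref{limit}).

In (\ref{integral}), we now write
$$
|\chi(h)|=Be^{-t},\qquad\log|h|=r\lambda-\lambda_{0},\qquad r=\log B-t+\langle\chi,\lambda_{0}\rangle,
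$$
where $\lambda$ lies in the slice $\cc_{1}$ of $\cc$ on which $\chi=1$. Let $\bar n_{B}(\lambda,t)$ be the mean value of $n(h,t)$ over the corresponding compact fiber if $r>0$, and $0$ otherwise. Then
$$
\frac{\mathcal{N}(B)}{B(\log B)^{b-1}}=\kappa\int_{t_{0}}^{\infty}\int_{\cc_{1}}e^{-t}\Big(\frac{r}{\log B}\Big)^{b-1}\bar n_{B}(\lambda,t)\,\frac{d\lambda}{d\chi}\,dt.
$$
The integrand is $O(e^{-t})$, uniformly for $B\geq2$. Almost every $\lambda\in\cc_{1}$ is regular. For such a $\lambda$ and a fixed $t$, any choice of points $h$ in the fibers gives a regular sequence as $B\to\infty$. By (\ref{limit}) and dominated convergence, the right side tends to
$$
\kappa\,\alpha_{\cc}\int_{t_{0}}^{\infty}e^{-t}\,\nu(H\leq e^{t})\,dt=\kappa\,\alpha_{\cc}\int H^{-1}\,d\nu.
$$
This is the stated constant.
\end{proof}

Together with Proposition \ref{heights}, this proves Theorem \ref{main2}.

\subsection{Comparison with Peyre's constant}

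\begin{proof}[Proof of Theorem \ref{main1}]
Let $X'$ be a dense open subset of $Z^{*}/S$, and $Z'$ its inverse image. By Hilbert's Theorem 90, we have $X'(F)=Z'(F)/S(F)$ and $X(F_{v})=Z^{\xi}(F_{v})/S(F_{v})$. So Theorem \ref{general} applies, and we have to identify its constant.

Since $F[Z]$ is factorial with constant units, (A2) gives $\pic(X)=X^{*}(S)$, over $F$ as well as over $\overline{F}$. The effective cone is spanned by the weights of $S$ in $V$, and the anticanonical class is $\chi$. The dual of the effective cone is thus $\cc$, and $\alpha_{\cc}=\alpha(X)$ by definition. The variety $X\times S$ is birational to the rational variety $Z$, so the Brauer group of $X$ is that of $F$. Peyre's constant is therefore $\alpha(X)\tau(X)$, with
$$
\tau(X)=\kappa\prod_{v\mid\infty}\tau_{v}(X(F_{v}))\prod_{v\nmid\infty}(1-q_{v}^{-1})^{b}\,\tau_{v}(X(F_{v})).
$$
Here $\tau_{v}=\|s\|_{v}\,|s^{-1}|_{v}$ for any local generator $s$ of the anticanonical bundle. No power of the discriminant appears, because $\vol(\ba/F)=1$.

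In the proof of Proposition \ref{heights}, the section $s$ is identified with the function $\tilde s$ such that $\omega=\tilde s\cdot(dh/h)\wedge s^{-1}$, and $\|s\|_{v}=|\tilde s|_{v}/H_{v}$. Hence $\tau_{v}$ is the quotient of the $S(F_{v})$-invariant measure $H_{v}^{-1}|\omega|_{v}$ by $|dh/h|_{v}$. By (\ref{partition}), the local factor in Theorem \ref{general} is $\tau_{v}(X(F_{v}))$ for $v$ infinite, and $(1-q_{v}^{-1})^{b}\tau_{v}(X(F_{v}))$ for $v$ finite. This proves the formula.

Finally, let $\varphi\geq0$ be a continuous function on $\prod_{v}X(F_{v})$ which depends on finitely many places. If we replace $f$ by $f\varphi$ in the proof of Theorem \ref{general}, each point is counted with the weight $\varphi(x)$, and $\tau(X)$ is replaced by the integral of $\varphi$ for the Tamagawa measure. The equidistribution follows.
\end{proof}

\begin{rem}\label{examples}
Let $m=0$ and $S\supset\gm^{I}$, so that $Z^{\xi}$ is smooth, and put $\bar S=S/\gm^{I}$. Suppose that $g\in\bar S$ fixes a stable point of $G/P$. This point lies in the orbit of a $T$-fixed point under the connected centralizer of $g$, so the roots which are trivial on $g$ span $X^{*}(\bar S)\otimes\bq$. The action is therefore free if every spanning family of restricted roots generates $X^{*}(\bar S)$. This is the case when $\bar S$ is the image of a minuscule coweight, which exists in types $A$, $B$, $C$, $D$, $E_{6}$ and $E_{7}$. It is also the case for $S=D$ in type $A$.

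The action of $D$ is also free for the spinor variety of type $D_{5}$, which appears in the work of Serganova and Skorobogatov \cite{ss} on quartic del Pezzo surfaces. Indeed, a non-trivial $g$ would have a centralizer of type $D_{2}\times D_{3}$. Its fixed components $\bp^{1}\times\bp^{3}$ are too small to contain an orbit of dimension $5$. An unstable divisor would be the zero set of one of the $16$ spinor coordinates, and any $15$ of the weights still contain $0$ in the interior of their convex hull. So (A2) holds for $\xi$ near $\chi$, and we get smooth projective fivefolds whose counting function grows like $B(\log B)^{5}$.
\end{rem}

\begin{rem}\label{limits}
When the stabilizers are non-trivial, we do not treat small raising functions. In particular, we do not prove Manin's conjecture for the usual heights of the singular variety $X$. For such a height, a point can be much lower than its minimal model. One would need a version of Corollary \ref{upper} with congruence conditions to moduli which exceed the sides of the box, and (\ref{cover}) does not provide it.
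\end{rem}

\end{document}
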